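\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[textwidth=15cm,textheight=22cm,hcentering]{geometry}
\usepackage{titlesec}
\titleformat{\section}[block]{\large\bfseries}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{0.5em}{}[.]
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PE}{\mathcal{P}_E}
\newcommand{\cO}{\mathcal{O}}
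\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Omin}{\mathbb{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Neg}{\mathrm{Neg}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Rep}{Rep}
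\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Rigidity for Elliptic Convolution, Instantons of Charge One,\\ and Motivic Sheaves with Prescribed Tannaka Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on any complex elliptic curve, every connected reductive group is the Tannaka group, for the convolution product, of a perverse sheaf of geometric origin. The sheaf comes from a family of varieties over a number field whenever the curve is defined over one. In particular Katz' motivic sheaves of type $G_2$ have counterparts of types $F_4$, $E_6$, $E_7$ and $E_8$, of generic ranks $6$, $6$, $12$ and $60$. The proof rests on a convolution analogue of the theorem that rigid local systems are motivic.
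\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $E$ be a complex elliptic curve. Its group law $\mathrm{add}\colon E\times E\to E$ defines a product on constructible complexes, the \emph{convolution}
\[
K_1\ast K_2=R\,\mathrm{add}_*(K_1\boxtimes K_2).
\]
Under this product the semisimple perverse sheaves without smooth summand form a neutral Tannakian category $\PE$, see \cite{Kat15,KW}. Each $K\in\PE$ thus determines a reductive group $G_K\subseteq\GL(H^0(E,K))$. The case of arithmetic interest is that of a sheaf \emph{of geometric origin}, such as $K=j_*L[1]$ where $L$ is a summand of the cohomology of a smooth projective family over a dense open subset of $E$. The cohomology groups of the twists of $K$ by characters of finite order are then pieces of the cohomology of varieties fibred over $E$, and in Katz' theory it is $G_K$ that governs the distribution of their Frobenius classes. One wants to know \emph{which groups arise from sheaves of geometric origin}.

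Katz discovered that $G_2$ does, for sheaves of rank two built from Beauville's elliptic surfaces \cite{Kat15}. Collas, Dettweiler, Reiter and Sawin obtained the same group for all their seven-point sheaves, by a computer calculation of the monodromy of $K\ast K$ \cite{CDRS}. In higher dimension, Kr\"amer found $E_6$ on the intermediate Jacobians of cubic threefolds \cite{Kra16}. These examples come from special varieties, and to our knowledge the literature contains none of type $F_4$, $E_7$ or $E_8$. Motivic local systems with exceptional monodromy group in the ordinary sense are known \cite{DR10,Yun}, but the monodromy group of $L$ does not determine the Tannaka group of $j_*L[1]$.

\bigskip

This paper answers the question for connected groups. We prove that \emph{for every $E$ and every connected reductive group $G$, there is a sheaf $K\in\PE$ of geometric origin with $G_K\simeq G$, which comes from varieties over $\overline{\QQ}$ if $E$ is defined over $\overline{\QQ}$} (Thm.~\ref{thm:main}). For $G$ almost simple, the sheaf attached to a representation has generic rank equal to its Dynkin index, see Tab.~\ref{tab:ranks}.

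\begin{table}[h]\centering
\begin{tabular}{lccccc}\toprule
$G_K$ & $G_2$ & $F_4$ & $E_6$ & $E_7$ & $E_8$\\ \midrule
$\dim H^0(E,K)$ & $7$ & $26$ & $27$ & $56$ & $248$\\
generic rank of $K$ & $2$ & $6$ & $6$ & $12$ & $60$\\ \bottomrule
\end{tabular}
\caption{Simple sheaves of geometric origin with exceptional Tannaka group}\label{tab:ranks}
\end{table}

We construct the sheaves first and find the varieties afterwards. On $\mathbb{P}^1$ the second step is provided by Katz' theorem on rigid local systems \cite{Kat96}, a case of a conjecture of Simpson \cite{Sim92}. On an elliptic curve, rigidity in this sense is too restrictive. We call $K$ \emph{$\ast$-rigid} if twisting by characters is the only way to deform it while keeping both its local monodromy and its Tannaka group. This is a numerical condition on one local monodromy matrix (Def.~\ref{def:rigid}). Our second result is that \emph{a $\ast$-rigid sheaf with finite monodromy on its vanishing cycles is, up to a twist, of geometric origin} (Thm.~\ref{thm:rigid}).

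\bigskip

Two earlier ideas are used. The first is Kr\"amer's description of $G_K$ as the structure group of the Fourier--Mukai transform of $K$ \cite[\S3]{Kra22}. We run it backwards, starting from a $G$-bundle of instanton number one on a ruled surface. This is a de Rham form of the Nahm transform of doubly periodic instantons \cite{Jar,Moc}, and the same surface serves to study $\cD$-modules in \cite{BZN}. The second is F{\ae}rgeman's method for proving that rigid $G$-local systems are motivic, by means of the spectral action of geometric Langlands theory \cite{Fae}. His theorem does not apply here, because the group we fix is not a monodromy group. We adapt the method by encoding the convolution invariants of $K$ in the support of a Hecke operator. Only the unramified theory for $\GL_n$ is needed.

\bigskip

Section~\ref{sec:conv} recalls the Tannakian formalism and defines $\ast$-rigidity. Section~\ref{sec:inst} attaches a tensor functor $\Rep(G)\to\PE$ to a minimal nilpotent element and a grading of $\Lie G$. In Section~\ref{sec:lie} we choose these data, in every type, so that the resulting sheaves are $\ast$-rigid. Section~\ref{sec:geom} proves that $\ast$-rigidity implies geometric origin, and Section~\ref{sec:main} deduces the main theorem. No machine computation is used.

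\bigskip

\noindent\emph{Convention.} Varieties, groups and coefficients of sheaves are complex, unless stated otherwise. Perverse sheaves are identified with regular holonomic $\cD$-modules, and $\rk K$ is the generic rank of $K$.

\section{Convolution and Rigidity on Elliptic Curves}\label{sec:conv}

\subsection{The Tannakian Category}
Write $\delta_p$ for the skyscraper sheaf at $p\in E$, and $\Neg\subset\Perv(E)$ for the subcategory of smooth perverse sheaves. The following facts are in \cite[\S2]{Kat15}, \cite{KW}, \cite{Kra14} and \cite[\S1]{CDRS}.

\begin{prop}\label{prop:tann}\leavevmode
\begin{enumerate}[i)]
\item The category $(D^b_c(E),\ast)$ is rigid symmetric monoidal, with unit $\delta_0$ and dual $K^\vee=[-1]^*\mathbb{D}K$. Twisting by a local system of rank one on $E$ is a tensor autoequivalence.
\item The quotient $\Perv(E)/\Neg$ is neutral Tannakian. Its subcategory of semisimple objects is equivalent to the full subcategory $\PE\subset D^b_c(E)$ of semisimple perverse sheaves without smooth summand, which is stable under convolution and duality.
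\item The objects of Tannakian dimension one are the $\delta_p$. An object of $\PE$ with finite Tannaka group has finite support.
\end{enumerate}
\end{prop}

For $K\in\PE$ we thus have a fully faithful tensor functor $\Rep(G_K)\to\PE$. The image of $\Lie G_K$ is the \emph{adjoint sheaf} $\Ad K$. A simple object of Tannakian dimension greater than one has the form $j_*L[1]$, with $L$ an irreducible local system on a dense open subset $j\colon U\hookrightarrow E$. We call $\det L$ its \emph{generic determinant}.

Complexes \emph{of geometric origin} are understood as in \cite[6.2.4]{BBD}. The property is tested on the simple constituents of the perverse cohomology. It holds for local systems with finite monodromy, and it is preserved by the six operations and by direct summands. A simple perverse sheaf $j_*L[1]$ on a curve has it if and only if, after shrinking $U$, the local system $L$ is a direct summand of $R^if_*\CC$ for a smooth projective morphism $f\colon Y\to U$. This follows from resolution of singularities and the decomposition theorem, cf.~\cite[\S5]{Fae}.

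\subsection{Vanishing Cycles}
Let $\varphi(K)=\bigoplus_{p\in E}\varphi_p(K)$ be the vanishing cycles of $K\in\Perv(E)$. This is an exact functor to $E$-graded vector spaces with an automorphism, the monodromy. If $K_1$, $K_2$ and $K_1\ast K_2$ are perverse, the Thom--Sebastiani theorem \cite{Mas} and the properness of $\mathrm{add}$ give a functorial isomorphism
\begin{equation}\label{eq:TS}
\varphi(K_1\ast K_2)\simeq\varphi(K_1)\otimes\varphi(K_2),
\end{equation}
compatible with grading and monodromy, cf.~\cite[\S3.1]{CDRS}.

We call a class in $\Ext^1(K_1,K_2)$, with $K_i\in\PE$, \emph{locally trivial} if $\varphi$ takes the corresponding extension to one which splits compatibly with the monodromy. This holds if the extension splits on a disc around each point. Locally trivial classes are stable under composition with morphisms of $\PE$ and, by \eqref{eq:TS}, under convolution with an object of $\PE$.

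For $M=j_*L[1]$, let $\nu(M)$ be \emph{the number of Jordan blocks of size one and eigenvalue one in the local monodromy of $L$ at the origin}.

\begin{lem}\label{lem:nu}
For $M=j_*L[1]\in\PE$, the locally trivial classes in $\Ext^1(\delta_0,M)$ form a subspace of dimension $\nu(M)$.
\end{lem}

\begin{proof}
Let $\psi$ be the nearby fibre of $L$ at $0$, with monodromy $m$. Then $\varphi_0(M)=(m-1)\psi$, the map $\mathrm{can}$ is $m-1$, and $\mathrm{var}$ is the inclusion. An extension adds a vector $e$ to $\varphi_0(M)$, and is classified by $v=\mathrm{var}(e)$ in $\psi/(m-1)\psi$. The monodromy sends $e$ to $e+(m-1)v$. So the locally trivial classes form the kernel of the surjection
\[
m-1\colon\ \psi/(m-1)\psi\longrightarrow(m-1)\psi/(m-1)^2\psi .
\]
The source counts the unipotent Jordan blocks, and the target those of size at least two.
\end{proof}

\subsection{Deformations with Fixed Tannaka Group}
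Let $G$ be connected semisimple and let $\Phi\colon\Rep(G)\to\PE$ be a tensor functor. Put $\Def(W)=\Ext^1(\delta_0,\Phi(W))$. This functor is exact, as $\Rep(G)$ is semisimple. For $K=\Phi(V)$, the map $\kappa\mapsto(\kappa\ast\id_{K^\vee})\circ\mathrm{coev}$ identifies $\Ext^1(K,K)$ with $\Def(\End V)$. A class $\kappa\colon K\to K[1]$ acts on $K^{\ast n}$ by
\[
\kappa^{(n)}=\sum\id\ast\dots\ast\kappa\ast\dots\ast\id .
\]

\begin{lem}\label{lem:inv}
Let $\fg_V\subseteq\End V$ be the image of $\Lie G$. If $s\circ\kappa^{(n)}=0$ for all $n$ and all morphisms $s\colon K^{\ast n}\to\delta_0$, then $\kappa\in\Def(\fg_V)$.
\end{lem}

\begin{proof}
The image of $G$ is a reductive subgroup of $\SL(V)$, hence it is the stabilizer of its invariant linear forms $s$ on the powers $V^{\otimes n}$. So $\fg_V$ is the common kernel of finitely many equivariant maps
\[
D_s\colon\End V\to(V^{\otimes n})^\vee,\qquad X\mapsto s\circ X^{(n)}.
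\]
These maps are built from $s$, the symmetry and the evaluation, so that $\Def(D_s)$ sends $\kappa$ to $\Phi(s)\circ\kappa^{(n)}$. One concludes by exactness of $\Def$.
\end{proof}

\begin{defn}\label{def:rigid}
A simple object $K\in\PE$ is \emph{$\ast$-rigid} if $G_K$ is connected and almost simple, and $\nu(\Ad K)=2$.
\end{defn}

The terminology is justified by the next statement. A class $\eta\in H^1(E,\CC)$ acts on any complex by cup product, and $\eta\cdot\id_K$ is the first order deformation of $K$ given by twisting.

\begin{prop}\label{prop:rigid}
Let $K$ be $\ast$-rigid. Every locally trivial class $\kappa\in\Ext^1(K,K)$ which lies in $\Def(\Lie G_K)$ equals $\eta\cdot\id_K$ for some $\eta\in H^1(E,\CC)$.
\end{prop}

\begin{proof}
Such a $\kappa$ corresponds to a locally trivial class in $\Ext^1(\delta_0,\Ad K)$. By Lem.~\ref{lem:nu} these $\kappa$ form a space of dimension at most two. The classes $\eta\cdot\id_K$ vanish on discs, so they are locally trivial. Since $\mathrm{add}^*\eta=\pr_1^*\eta+\pr_2^*\eta$, one has
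\begin{equation}\label{eq:eta}
(\eta\cdot\id_K)^{(n)}=\eta\cdot\id_{K^{\ast n}}.
\end{equation}
As $\eta$ acts by zero on $\delta_0$, Lem.~\ref{lem:inv} puts $\eta\cdot\id_K$ in $\Def(\Lie G_K)$. Finally, on the smooth locus $U$ the trace of $\eta\cdot\id_K$ is $\rk K\cdot\eta|_U$, which is nonzero for $\eta\neq0$. So these classes fill a space of dimension two.
\end{proof}

\section{Tensor Functors from Instantons of Charge One}\label{sec:inst}

Let $G$ be almost simple and simply connected, with maximal torus $T$, and let $\ft\subset\fg$ be their Lie algebras. Let $\theta^\vee$ be the coroot of the highest root and $h^\vee$ the dual Coxeter number. The minimal nilpotent orbit $\Omin\subset\fg$ is the orbit of a long root vector. It is a cone of dimension $2h^\vee-2$. The \emph{Dynkin index} of a representation $V$ is $I(V)=\frac12\tr_V\bigl((\theta^\vee)^2\bigr)$, and $I(\fg)=2h^\vee$.

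\subsection{Minimal Data}

\begin{defn}\label{def:datum}
A \emph{datum} for $\fg$ consists of a closed subgroup $A\subseteq T$ of positive dimension with $A/A^0$ cyclic, and of an element $B\in\Omin$, such that:
\begin{enumerate}[a)]
\item $\Lie A$ and the $A$-conjugates of $B$ generate $\fg$;
\item the $A$-invariant component $b$ of $B$ lies in $\ft$.
\end{enumerate}
We write $\fl=\fg^A$, and $\fz$ for the centralizer of $b$ in $\fl$. A representation is \emph{small} if all eigenvalues of $b$ on it have absolute value less than $1/2$.
\end{defn}

The character group $X^*(A)$ has cyclic torsion, so we can choose an injective homomorphism $a\colon X^*(A)\to E(\CC)$. For $p\in E$ let $V_p\subseteq V$ be the $A$-eigenspace of the character $a^{-1}(p)$, and zero if there is no such character.

\begin{thm}\label{thm:inst}
Let $(A,B)$ be a datum for which all $\Lambda^j\fg$ are small. There is a fully faithful tensor functor $\Phi\colon\Rep(G)\to\PE$ such that:
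\begin{enumerate}[i)]
\item $\rk\Phi(V)=I(V)$ for all $V$;
\item if $V$ is small, then $\varphi_p(\Phi(V))\simeq V_p$, with monodromy $\exp(2\pi ib)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:nu}
In this situation $\nu(\Phi(\fg))=2h^\vee-\dim\fl-\dim\fz$.
\end{cor}

\begin{proof}
The sheaf $\Phi(\fg)$ is simple of rank $2h^\vee$. Its vanishing cycles at $0$ are $\fl$, with a semisimple monodromy whose fixed space is $\fz$. So the local monodromy has $\dim\fl-\dim\fz$ eigenvalues different from one and $\dim\fz$ unipotent blocks of size two. The remaining blocks are trivial.
\end{proof}

The proof of the theorem occupies the rest of this section.

\subsection{A Bundle on a Ruled Surface}
Let $\hat E$ be the dual curve and $P$ the normalized Poincar\'e bundle on $E\times\hat E$. Put $L_p=P^{-1}|_{\{p\}\times\hat E}$. The moduli space $E^\natural$ of line bundles with connection on $E$ is a $\mathbb{G}_a$-torsor over $\hat E$. We complete it to a $\mathbb{P}^1$-bundle $\pi\colon S\to\hat E$ by adding a section $D$. One has $D^2=0$, $K_S\equiv-2D$ and $\chi(\cO_S)=0$.

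Fix an invariant vector field $\partial=d/dx$ on $E$. The pullback of $P$ to $E\times E^\natural$ carries the universal connection along $E$. A local section of $E^\natural\to\hat E$ gives a fibre coordinate $w$, with $D=\{w=\infty\}$, in which $\nabla_\partial=\nabla^0_\partial+w$ and $\nabla^0$ is independent of $w$. By Laumon and Rothstein \cite{Lau,Rot}, see also \cite[\S3]{Kra22}, the functor
\[
\Psi(\mathcal F)=R\pr_{E*}(P\otimes\mathcal F)[1]
\]
is an equivalence from the bounded derived category of quasi-coherent sheaves on $E^\natural$ to that of $\cD_E$-modules. It is a tensor functor from $\otimes$ to $\ast$, and it sends $\pi^*L_p$ to $\delta_p$. The derived fibres of $\mathcal F$ compute the cohomology of the twists of $\Psi(\mathcal F)$ by local systems of rank one. In particular smooth $\cD$-modules correspond to complexes with finite support.

The homomorphism $a$ defines a $T$-bundle $\cT$ on $\hat E$ with associated bundles $\cT_V=\bigoplus_pV_p\otimes L_p$. Its fibre at the origin is canonically trivial. Choose a neighbourhood of the origin, an extension of this trivialization to it, a local parameter $t$ which vanishes only at the origin, and a fibre coordinate $w$. Let $\rho\colon\SL_2\to G$ be a homomorphism whose derivative sends $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ to $B$.

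We define a $G$-bundle $\cQ$ on $S$. Outside the fibre $t=0$ it is induced from $\pi^*\cT$. Along that fibre it is extended by the frames
\begin{equation}\label{eq:frames}
\exp\Bigl(\frac{B}{tw}\Bigr)\quad\text{for }w\neq0,\qquad\qquad
\rho\begin{pmatrix}0&1/t\\-t&w\end{pmatrix}\quad\text{for }w\neq\infty .
\end{equation}
They define the same extension on the overlap, since the second is the first multiplied on the right by $\rho\left(\begin{smallmatrix}1/w&0\\-t&w\end{smallmatrix}\right)$. The first frame shows that $\cQ_V|_D=\cT_V$.

\begin{lem}\label{lem:RR}
For all $n\in\ZZ$ and $x\in E$ one has $\chi\bigl(S,\cQ_V(nD)\otimes\pi^*L_x^{-1}\bigr)=-I(V)$.
\end{lem}

\begin{proof}
Chern numbers do not change when $\cT$ is deformed to the trivial bundle. In that case $\cQ$ is induced by $\rho$ from an $\SL_2$-bundle. The vector $(1,0)$ defines a section of the associated bundle of rank two, which reads $(1,0)$ in the first frame and $(w,t)$ in the second. So this bundle has $c_2=1$. It follows that $c_1(\cQ_V)\equiv0$ and $\mathrm{ch}_2(\cQ_V)=-I(V)$, and Riemann--Roch gives the claim.
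\end{proof}

We also need $\cQ$ on the first order neighbourhood $2D$ of $D$. The function $u=1/w$ is well defined modulo $u^2$, so $2D=\hat E\times\operatorname{Spec}\CC[u]/(u^2)$. Identify $H^1(\hat E,\cO)$ with $\CC$ so that $c$ is the class of the deformation $L_{p+cu}$ of $L_p$. First order deformations of $\cT_V$ are classified by
\[
H^1(\hat E,\End\cT_V)=\bigoplus_p\End V_p .
\]
By \eqref{eq:frames}, the bundle $\cQ_V|_{2D}$ is the constant deformation reglued by $1+uB/t$. The principal part $1/t$ has a nonzero class in $H^1(\hat E,\cO)$, and the diagonal blocks of $B$ are those of $b$. After rescaling $t$, the class of $\cQ_V|_{2D}$ is therefore $-b$. The bundle $\cO(D)|_D$ is trivialized by $w$. If $c_D\in\CC$ is the class of $\cO(D)|_{2D}$, then
\begin{equation}\label{eq:class}
\cQ_V(nD)|_{2D}\quad\text{has class}\quad nc_D-b.
\end{equation}

\subsection{The Fourier--Mukai Transform}
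Define $\Phi(V)=\Psi(\cQ_V|_{E^\natural})$. This is a tensor functor.

\begin{prop}\label{prop:FM}
The complex $\Phi(V)$ is a regular holonomic $\cD$-module with no nonzero smooth submodule or quotient. It satisfies i) and ii) of Thm.~\ref{thm:inst}. Moreover $c_D=-1$.
\end{prop}

\begin{proof}
Put $M^i_n=R^i\pr_{E*}\bigl(P\otimes\cQ_V(nD)\bigr)$, the direct image from $E\times S$. Then $H^{i-1}(\Phi(V))=\varinjlim_nM^i_n$. The direct image of $P\otimes\cT_V$ from $E\times D$ is concentrated in degree one, where it is $\bigoplus_pV_p\otimes\CC(p)$.

Let $x$ be a point with $V_x=0$. The cohomology of $\cQ_V(nD)\otimes\pi^*L_x^{-1}$ is then independent of $n$. Its $H^0$ vanishes, as a section would vanish to infinite order along $D$. Its $H^2$ vanishes for the same reason by Serre duality. So $M^1_n$ has rank $I(V)$ by Lem.~\ref{lem:RR}, and the torsion free sheaf $M^0_n$ is zero. The coherent sheaves $M^2_n$ have surjective transition maps, and their limit is zero because $E^\natural$ is affine over a curve. Hence they vanish for large $n$.

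It follows that $\Phi(V)$ is a single $\cD$-module, the increasing union of the $M_n:=M^1_n$, and that for large $n$
\[
\mathrm{gr}_n:=M_n/M_{n-1}=\bigoplus_pV_p\otimes\CC(p).
\]
The formula for $\nabla_\partial$ shows that $\partial M_n\subseteq M_{n+1}$, and that $\partial\colon\mathrm{gr}_n\to\mathrm{gr}_{n+1}$ is multiplication by $w$, an isomorphism. So for large $n$ the coherent sheaf $M_n$ generates $\Phi(V)$, and near each point $p$ it is stable under $(x-p)\partial$. Thus $\Phi(V)$ is regular holonomic of generic rank $I(V)$. Since $\cQ_V$ is locally free, all twists of $\Phi(V)$ have cohomology in degree zero only. A smooth submodule or quotient would give some twist a nonzero $H^{-1}$ or $H^1$.

The sheaf $M_{n+1}/M_{n-1}$ is the transform of $\cQ_V((n+1)D)|_{2D}$. By \eqref{eq:class} this bundle is a sum of line bundles $L_{p+cu}$, where $c$ runs over the eigenvalues of $(n+1)c_D-b$ on $V_p$. The transform of $L_{p+cu}$ is $\CC[u]/(u^2)$, with $x-p$ acting as $cu$. Multiplication by $u$ from $\mathrm{gr}_{n+1}$ to $\mathrm{gr}_n$ is inverse to $\partial$. Hence $(x-p)\partial$ acts on the stalk $V_p$ of $\mathrm{gr}_n$ as $(n+1)c_D-b$. As $\partial$ lowers the eigenvalues of $(x-p)\partial$ by one, we get $c_D=-1$.

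The space $\varphi_p(\Phi(V))$ is the sum of the generalized eigenspaces of $(x-p)\partial$ on the formal completion at $p$, for a system of representatives of $\CC/\ZZ$ with very negative real parts. The monodromy is $\exp(-2\pi i(x-p)\partial)$. If $V$ is small, no two eigenvalues of $b$ differ by a nonzero integer, so this sum can be identified with the stalk of a single $\mathrm{gr}_n$. This proves ii).
\end{proof}

\begin{lem}\label{lem:sections}
Let $W$ be a small representation and $s$ a nonzero section of $\cQ_W\otimes\pi^*L_p^{-1}$ over $E^\natural$. Then $p=0$, and $s$ is the section defined by a $G$-invariant vector of $W$.
\end{lem}

\begin{proof}
Let $n\in\ZZ$ be the exact order of pole of $s$ along $D$. The leading coefficient is a nonzero vector $v\in H^0(\hat E,\cT_W\otimes L_p^{-1})=W_p$. It extends to $2D$, so $(n+b)v=0$ by \eqref{eq:class}. As $W$ is small, $n=0$.

Thus $s$ is regular on $S$. Outside $t=0$ the bundle is a pullback by $\pi$, so there $s=\pi^*v$. In our trivialization $s$ is given by a vector $v(t)$ with $v(0)=v$. By \eqref{eq:frames}, $\exp(-B/tw)\,v(t)$ is regular at $t=0$, and the coefficient of $1/w$ gives $Bv=0$. Since $v$ is an eigenvector of $A$, the line $\CC v$ is stable under $\Lie A$ and is killed by all $A$-conjugates of $B$. It is therefore stable under $\fg$, so $v$ is invariant and $p=0$.
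\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:inst}]
Consider $\Phi$ as a tensor functor to $\Perv(E)/\Neg$. It corresponds to a homomorphism from the Tannaka group of this category to $G$, with image $H$, say.

An $H$-stable line in $W=\Lambda^j\fg$ gives a monomorphism $\delta_p\to\Phi(W)$ in the quotient category. Applying $\Psi^{-1}$ gives a nonzero section of $\cQ_W\otimes\pi^*L_p^{-1}$ outside a finite subset of $E^\natural$, which determines the monomorphism. This section extends to the surface $E^\natural$. By Lem.~\ref{lem:sections} the line is $G$-invariant.

Applied to the top exterior power of $\Lie H$, this shows that $\Lie H$ is an ideal of $\fg$. The group $H$ is infinite by Prop.~\ref{prop:tann} iii), because $\rk\Phi(\fg)>0$. So $H=G$. Hence $\Phi$ is fully faithful, and for $V$ irreducible $\Phi(V)$ is simple in the quotient category. Having no smooth submodule or quotient, it is a simple perverse sheaf, and it lies in $\PE$.
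\end{proof}

\section{Rigid Data in Simple Lie Algebras}\label{sec:lie}

\subsection{A Dimension Count}
We call a datum \emph{rigid} if
\[
\dim\fl+\dim\fz=\dim\Omin=2h^\vee-2 .
\]
By Cor.~\ref{cor:nu} this is the condition $\nu(\Phi(\fg))=2$. An element of $\ft$ is \emph{rational} if all roots take rational values on it.

\begin{thm}\label{thm:data}
Every simple Lie algebra has a rigid datum for which $b$ is rational.
\end{thm}

The isogeny type of $G$ plays no role here. One can replace $A$ by its image under an isogeny, or by the group generated by the identity component of its preimage and one lift of a generator of $A/A^0$. We write $\pr\colon\fg\to\fl=\fg^A$ for the $A$-equivariant projection.

\begin{lem}\label{lem:moment}
Let $A\subseteq T$ be a closed subgroup and $B\in\fg$ any element with zero centralizer in $\fl$. Let $\fz$ be the centralizer of $\pr(B)$ in $\fl$. Then the map $\pr\colon G\cdot B\to\fl$ is smooth at $B$, and
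\[
\dim G\cdot B\geq\dim\fl+\dim\fz .
\]
\end{lem}

\begin{proof}
For the Killing form, the orthogonal of $\pr([\fg,B])$ in $\fl$ is the centralizer of $B$ in $\fl$. So the differential is onto. Its kernel contains $[\fz,B]$, which has dimension $\dim\fz$.
\end{proof}

Condition a) of Def.~\ref{def:datum} is Zariski open in $B$, and it implies that $B$ has zero centralizer in $\fl$. So $\pr$ maps the elements of $\Omin$ which satisfy a) onto an open subset of $\fl$. Given a rigid datum, this open set meets the centre of $\fz$, which is a rational subspace of $\ft$. It therefore contains a rational element whose centralizer in $\fl$ is exactly $\fz$. \emph{It is thus enough to find one rigid datum in each type.}

For the types $A_r$ and $C_r$ one has $\dim\Omin=2r$. Take $A=T$ and $B$ general. All root components of $B$ are nonzero, because $\Omin$ is irreducible and spans $\fg$. This is a rigid datum, with $\fl=\fz=\ft$. The next lemma reduces the remaining classical types to $B_3$ and $D_4$, since $\fso_5$ and $\fso_6$ have types $C_2$ and $A_3$.

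\begin{lem}\label{lem:so}
Let $n\geq5$. If $\fso_n$ has a rigid datum, so has $\fso_{n+4}$.
\end{lem}

\begin{proof}
For a quadratic space $V$, the minimal orbit of $\fso(V)=\Lambda^2V$ consists of the $v_1\wedge v_2$ where $v_1,v_2$ span an isotropic plane. Let $(A,v_1\wedge v_2)$ be a rigid datum with $A\subset\SO(V)$. Let $U$ be a plane with basis $e_1,e_2$, and give $V'=V\oplus U\oplus U^\vee$ its natural form. Put
\[
A'=A\times\Gm,\qquad B'=(v_1+e_1+e_2^*)\wedge(v_2+e_2-e_1^*),
\]
where $\Gm$ acts with weights $0,1,-1$ on $V,U,U^\vee$. The two factors of $B'$ span an isotropic plane.

The component of $B'$ of $\Gm$-weight zero is $v_1\wedge v_2-(e_1\wedge e_1^*+e_2\wedge e_2^*)$, and the term in brackets lies in $\Lie\Gm$. So the algebra generated as in a) contains $\fso(V)$. The components of weights $\pm1$ are tensors of rank two in $V\otimes U$ and $V\otimes U^\vee$. They generate these $\fso(V)$-modules, which in turn generate $\fso(V')$. Finally $\fl'=\fl\oplus\fgl(U)$ and $\fz'=\fz\oplus\fgl(U)$, while $\dim\Omin=2n-6$ also increases by $8$.
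\end{proof}

\subsection{Matrices with Prescribed Diagonal Blocks}
The other seven types will be reduced to the following linear algebra.

\begin{lem}\label{lem:blocks}
Let $x,y,z\in\CC$ be distinct.
\begin{enumerate}[i)]
\item If $\gamma_1\neq\gamma_2$ and $\gamma_1+\gamma_2+\beta=x+y+z$, there is a matrix with eigenvalues $x,y,z$ and diagonal blocks $\diag(\gamma_1,\gamma_2)$ and $(\beta)$.
\item Let $b_1$ be a diagonal matrix of size $4$ with distinct entries. Let $b_2$ be $\diag(\beta,\beta')$ or $\diag(\beta,\beta,\beta')$, with $\beta,\beta',z$ distinct, and let $k$ be its size. If $\tr b_1+\tr b_2=2x+2y+kz$, there is a diagonalizable matrix with diagonal blocks $b_1,b_2$, and with eigenvalues $x,y,z$ of multiplicities $2,2,k$.
\end{enumerate}
\end{lem}

Part ii) uses a triple from Simpson's even family \cite{Sim91}, an argument with flags as in \cite{CB}, and the additive middle convolution of \cite{DR00}. We give the short proof.

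\begin{proof}
For i), take the last row $(1,1,\beta)$ and the last column $(u_1,u_2,\beta)$. The characteristic polynomial is
\[
(\lambda-\gamma_1)(\lambda-\gamma_2)(\lambda-\beta)-u_1(\lambda-\gamma_2)-u_2(\lambda-\gamma_1).
\]
It can be any monic cubic with the given sum of roots.

For ii), write $\CC^4=U\oplus U$, let $\Delta\colon U\to\CC^4$ be the diagonal, and let $\ell_1,\ell_2,\ell_3$ be distinct lines in $U$. Let $\mathfrak p_0,\mathfrak p_1,\mathfrak p_2\subset\fgl_4$ be the stabilizers of the flags
\[
U\oplus0,\qquad \Delta\ell_2\subset\Delta U\subset\Delta U+(\ell_3\oplus0),\qquad 0\oplus U\subset\ell_1\oplus U,
\]
and $\mathfrak n_i$ their nilradicals. An element of all three has the form $g\oplus g$ with $g$ preserving three lines, so it is scalar. Taking orthogonals gives $\mathfrak n_0+\mathfrak n_1+\mathfrak n_2=\fsl_4$.

Choose central elements $C_i$ of Levi factors of the $\mathfrak p_i$ which are conjugate respectively to
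\[
\diag(x,x,y,y)-z,\qquad b_1-z,\qquad (b_2-z)\oplus0_{4-k}.
\]
The centralizer of $C_i$ is that Levi factor, so every element of $C_i+\mathfrak n_i$ is conjugate to $C_i$. As $C_1+C_2-C_0$ has trace zero, there are $R_i\in C_i+\mathfrak n_i$ with $R_1+R_2=R_0$. Factor $R_2=QQ'$ through its image $\CC^k$, so that $Q'Q$ is conjugate to $b_2-z$. Put
\[
X=z+\begin{pmatrix}R_1\\Q'\end{pmatrix}\begin{pmatrix}1&Q\end{pmatrix}.
\]
The product of the two factors in the opposite order is $R_0$, which is invertible and diagonalizable. So $X$ is diagonalizable with the required eigenvalues. Its diagonal blocks are conjugate to $b_1$ and $b_2$, and a block diagonal conjugation finishes the proof.
\end{proof}

\subsection{Cyclic Gradings}
For each remaining type we use the grading $\fg=\bigoplus_{i\in\ZZ/d}\fg_i$ in Tab.~\ref{tab:data}. It is defined by an element $t_0\in T$, and corresponds to removing one node from the extended Dynkin diagram \cite{BdS}. The first factor of $\fg_0$ is generated by long roots. We write $[m,n]$ for the Levi subalgebra of $\fsl_{m+n}$ with blocks of sizes $m$ and $n$. Let $A$ be generated by $t_0$ and by the torus whose Lie algebra is the centre of the Levi subalgebra $\fl\subset\fg_0$ given in the table. Then $\fg^A=\fl$.

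\begin{table}[h]\centering
\begin{tabular}{cclllccc}\toprule
$\fg$ & $d$ & $\fg_0$ & $\fg_1$ & $\fl$ & $\dim\fl$ & $\dim\fz$ & $\dim\Omin$\\ \midrule
$B_3$ & $2$ & $\fsl_2^{\,3}$ & $\CC^2\otimes\CC^2\otimes S^2\CC^2$ & $\fsl_2\oplus[1,1]^2$ & $5$ & $3$ & $8$\\
$D_4$ & $2$ & $\fsl_2^{\,4}$ & $(\CC^2)^{\otimes4}$ & $\fsl_2\oplus[1,1]^3$ & $6$ & $4$ & $10$\\
$G_2$ & $2$ & $\fsl_2^{\,2}$ & $\CC^2\otimes S^3\CC^2$ & $\fsl_2\oplus[1,1]$ & $4$ & $2$ & $6$\\
$F_4$ & $3$ & $\fsl_3^{\,2}$ & $\CC^3\otimes S^2\CC^3$ & $\fsl_3\oplus[2,1]$ & $12$ & $4$ & $16$\\
$E_6$ & $3$ & $\fsl_3^{\,3}$ & $(\CC^3)^{\otimes3}$ & $\fsl_3\oplus[2,1]^2$ & $16$ & $6$ & $22$\\
$E_7$ & $3$ & $\fsl_3\oplus\fsl_6$ & $\CC^3\otimes\Lambda^2\CC^6$ & $\fsl_3\oplus[4,2]$ & $27$ & $7$ & $34$\\ \midrule
$E_8$ & $3$ & $\fsl_9$ & $\Lambda^3\CC^9$ & $[6,3]$ & $44$ & $14$ & $58$\\ \bottomrule
\end{tabular}
\caption{Gradings, with the value of $\dim\fz$ required for rigidity}\label{tab:data}
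\end{table}

In each case $\fg_1$ contains $d$ long root vectors whose roots add up to zero. For $d=2$ take the highest and lowest weight vectors. For $d=3$ take, in the order of the table and for $i=1,2,3$,
\[
e_i\otimes e_i^2,\qquad e_i\otimes e_i\otimes e_i,\qquad e_i\otimes(e_{2i-1}\wedge e_{2i}),\qquad e_{3i-2}\wedge e_{3i-1}\wedge e_{3i}.
\]
They generate a subalgebra $\fsl_d$ whose part of degree zero is its Cartan subalgebra $\mathfrak c$, and whose nilpotent matrices of rank one belong to $\Omin$. A traceless diagonal matrix with nonzero entries $c_i$ is the diagonal of such a matrix, namely the one with all entries of row $i$ equal to $c_i$. Hence:
\begin{equation}\label{eq:c}
\text{a general element of $\mathfrak c$ is the degree zero part of an element of $\Omin$.}
\end{equation}
For $d=2$ such an element has a nonzero semisimple component in each factor of $\fg_0$. For $d=3$, the space $\mathfrak c$ is parametrized by triples with $x+y+z=0$, and \eqref{eq:c} holds when $x,y,z$ are distinct. The component in each factor $\fsl_{3m}$ of $\fg_0$ has eigenvalues $x,y,z$, each of multiplicity $m$, up to a nonzero constant depending on the factor.

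\begin{prop}\label{prop:six}
The first six algebras of Tab.~\ref{tab:data} have a rigid datum with $\fz=\ft$.
\end{prop}

\begin{proof}
We claim that $\pr\colon\Omin\to\fl$ is dominant. In \eqref{eq:c} the components in the factors of $\fg_0$ can be conjugated independently. In the first factor we get a general element of $\fsl_d$. Once it is fixed, the conjugacy class in each other factor projects dominantly to the chosen Levi subalgebra. This is clear for $[1,1]$, and it follows from Lem.~\ref{lem:blocks} for $[2,1]$ and $[4,2]$.

So we can choose $B\in\Omin$ such that $b=\pr(B)$ lies in $\ft$, the roots take distinct values on $b$, and $b$ lies in no proper subspace spanned by coroots. Let $\fh$ be generated by $\Lie A$ and the $A$-conjugates of $B$. We must show that $\fh=\fg$.

As $b\in\fh$, the algebra $\fh$ is the sum of $\fh\cap\ft$ and of some root spaces. Let $\mathfrak m\supseteq\ft$ be the Levi factor of $\fh+\ft$. The image of $B$ in $\mathfrak m$ is nilpotent, so its $\ft$-component $b$ lies in the span of the coroots of $\mathfrak m$. Hence $\mathfrak m$ is semisimple. The nilradical of $\fh+\ft$ is then zero, since otherwise the sum of its roots would be a nonzero character of $\mathfrak m$. So $\fh=\mathfrak m$.

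The minimal orbit of a simple Lie algebra consists of the nonzero $B$ for which $(\mathrm{ad}\,B)^2$ has image $\CC B$. By the Jacobson--Morozov theorem, this image contains the component of $B$ in each simple ideal of $\fh$. So $B$, and with it $b$, lies in a single ideal. By the choice of $b$, the algebra $\fh$ is simple of maximal rank $r$, and $B$ lies in its minimal orbit. Lem.~\ref{lem:moment} for $\fh$ gives
\[
\dim(\fl\cap\fh)\leq2h^\vee(\fh)-2-r .
\]
By \cite{BdS}, the proper simple subalgebras of maximal rank in our six cases are
\[
A_3\subset B_3,\qquad A_2\subset G_2,\qquad D_4\subset B_4\subset F_4,\qquad A_7\subset E_7 .
\]
For $\fh$ of type $A$, the inequality says that $\fl$ and $\fh$ have no common root. But $A_3\subset B_3$ and $A_2\subset G_2$ contain all long roots. The system $A_7\subset E_7$ is cut out by a character of order two of the root lattice, so it contains one of any three roots $\alpha,\alpha',\alpha+\alpha'$, and hence a root of $\fsl_3\subset\fl$. For $\fh$ of type $B_4$ or $D_4$ the right hand side is at most $8$, whereas $\fl\cap\fh$ contains $\ft$ and the long root $\fsl_3$, which span a space of dimension $10$. So $\fh=\fg$.
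\end{proof}

\subsection{The Case of $E_8$}
Here $b$ will not be regular in $\fl$, and we construct $B$ directly.

\begin{prop}\label{prop:E8}
The algebra of type $E_8$ has a rigid datum.
\end{prop}

\begin{proof}
Choose numbers $x,y,z,\gamma,\gamma',\beta,\beta'$ whose $\QQ$-linear relations are generated by
\begin{equation}\label{eq:rel}
x+y+z=0,\qquad x+y+3z-\gamma-\gamma'-2\beta-\beta'=0 .
\end{equation}
They are distinct. Lem.~\ref{lem:blocks} ii) gives a diagonalizable endomorphism $X_W$ of $W=\CC^4\oplus\CC^3$ with diagonal blocks $\diag(x,y,\gamma,\gamma')$ and $\diag(\beta,\beta,\beta')$, whose eigenspaces $W_x,W_y,W_z$ have dimensions $2,2,3$. Let $X_+$ and $X_-$ be its off-diagonal blocks.

Write $\CC^9=W\oplus\CC e\oplus\CC f$ and $X=X_W\oplus x\oplus y$. We take for $\fl=[6,3]$ the stabilizer of the decomposition $(\CC^4\oplus\CC e\oplus\CC f)\oplus\CC^3$. The matrix $X$ has eigenvalues $x,y,z$, each of multiplicity three. By the construction of \eqref{eq:c} and conjugation in $\SL_9$, there is an element
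\[
B=X+\omega+\omega'\in\Omin\subset\fsl_9\oplus\Lambda^3\CC^9\oplus(\Lambda^3\CC^9)^\vee .
\]
Here $\omega$ is a sum of nonzero vectors of the three lines $\Lambda^2W_x\wedge e$, $\Lambda^2W_y\wedge f$ and $\Lambda^3W_z$, and $\omega'$ is a sum of nonzero vectors of the dual lines. We have
\[
b=\pr(B)=\diag(x,y,\gamma,\gamma',x,y)\oplus\diag(\beta,\beta,\beta'),
\]
so $\dim\fz=14$, as required. It remains to show that the algebra $\fh$ generated by $\Lie A$ and the $A$-conjugates of $B$ is $\fg$. It contains $b$, $X_\pm$, $\omega$ and $\omega'$.

\medskip

We first show that $W$ is simple as a module over the algebra generated by $X_W$ and the projector onto $\CC^4$. Let $W'$ be the simple subquotient in which the eigenvalue $\gamma$ of the first block occurs. The trace of $X_W$ on $W'$ is the sum of the traces of its two diagonal blocks. This is a $\QQ$-linear relation whose coefficients add up to zero and in which $\gamma$ occurs once, so it is the second relation of \eqref{eq:rel}.

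Let $j_x,j_y\in\{0,1\}$ be the multiplicities of $x,y$ in the first block on $W'$, and $j=j_x+j_y$. Comparing coefficients, the two blocks on $W'$ have sizes $2+j$ and $3$, and $X_W$ has multiplicities $1+j_x$, $1+j_y$ and $3$. By Schur's lemma we can apply Lem.~\ref{lem:moment} in $\fsl(W')$. It gives
\[
(5+j)^2-(11+3j)\ \geq\ \bigl((2+j)^2+8\bigr)+(6+j).
\]
This says $j\geq2$, so $W'=W$.

\medskip

Let $\fs$ be the smallest rational subspace of $\ft$ containing $b$. By \eqref{eq:rel} it is the centre of $\fz$, of dimension five. It normalizes $\fh$, because the normalizer of $\fh$ is an algebraic Lie algebra containing $b$. Let $\fk$ be generated by $\fs$ and $X_\pm$. Then $[\fk,\fk]\subseteq\fh\cap\fsl(W)$.

The algebra $\fk'=\fk|_W+\CC\,\id_W$ acts irreducibly on $W$ by the previous step. It contains every diagonal matrix on $W$ whose entries in the two $\beta$-positions agree, and in particular the projector onto the coordinate line $\ell$ of $\gamma$ along the coordinate complement $W''$. Decompose $\fk'$ under this projector. The subspace $\ell+\bigl(\fk'\cap\Hom(\ell,W'')\bigr)\ell$ is stable under $\fk'$, so $\fk'\supseteq\Hom(\ell,W'')$. Dually $\fk'\supseteq\Hom(W'',\ell)$. These two spaces generate $\fsl(W)$, hence $\fsl(W)\subseteq\fh$.

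Now $\fh$ is normalized by $\fsl(W)+\fs$, which contains $\ft$. Under this algebra the modules $\Lambda^2W\wedge e$, $\Lambda^2W\wedge f$ and $\Lambda^3W$ are simple and pairwise non-isomorphic, and $\omega$ has a nonzero component in each. So $\fh$ contains all three, and likewise their duals. Their brackets give $\Hom(W,\CC e\oplus\CC f)$ and $\Hom(\CC e\oplus\CC f,W)$. Thus $\fh$ contains $\fsl_9$, and then $\Lambda^3\CC^9$ and its dual.
\end{proof}

This completes the proof of Thm.~\ref{thm:data}.

\section{Geometric Origin of Rigid Sheaves}\label{sec:geom}

\subsection{The Spectral Action}
Let $X$ be a connected smooth projective curve and $n\geq1$. Let $\Bun$ be the stack of vector bundles of rank $n$ on $X$, and $\LS$ the derived stack of rank $n$ bundles with connection, which is quasi-smooth and of finite type. Write $\cD(-)$ for the derived category of $\cD$-modules. Let $\cE^+\in\QCoh(\LS)\otimes\cD(X)$ be the universal local system and $\cE^-$ its dual.

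For $e\in\{\pm\}^m$ let $\mathrm H_e\colon\cD(\Bun)\to\cD(\Bun\times X^m)$ be the composition of the Hecke functors for the standard representation and its dual, according to the signs. Up to shift, each of these is pullback and pushforward along the correspondence of modifications of length one, whose two projections are smooth and projective.

\begin{thm}\label{thm:GL}\leavevmode
\begin{enumerate}[i)]
\item There is an action $\star$ of $\QCoh(\LS)$ on $\cD(\Bun)$ for which $\mathrm H_e$ is the action of $\cE^{e_1}\boxtimes\dots\boxtimes\cE^{e_m}\in\QCoh(\LS)\otimes\cD(X^m)$.
\item For every irreducible $\sigma\in\LS(\CC)$ there is a nonzero regular holonomic object $\mathrm{Aut}_\sigma\in\cD(\Bun)$ with $\cC\star\mathrm{Aut}_\sigma\simeq\cC_\sigma\otimes\mathrm{Aut}_\sigma$ for all $\cC\in\QCoh(\LS)$, where $\cC_\sigma$ is the derived fibre.
\end{enumerate}
\end{thm}

Part i) is due to Drinfeld and Gaitsgory, see \cite[Cor.~4.5.5]{Gai} and \cite[\S1]{GR}. Part ii) is the existence of Hecke eigensheaves, which for $\GL_n$ goes back to \cite{FGV}. We use it in the form given in \cite{FR}; for regularity see \cite[Cor.~16.5.6]{AGKRRV}.

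\subsection{A Criterion on Projective Curves}
A \emph{test} $\tau$ on $X$ consists of a variety $Y$, a complex $N$ of geometric origin on $Y$, morphisms $g_1,\dots,g_m\colon Y\to X$ and signs $e_1,\dots,e_m$. For a local system $\sigma$ on $X$, with $\sigma^+=\sigma$ and $\sigma^-=\sigma^\vee$, put
\[
H_\tau(\sigma)=H^*_c\bigl(Y,\ N\otimes g_1^*\sigma^{e_1}\otimes\dots\otimes g_m^*\sigma^{e_m}\bigr).
\]
A class $\kappa\in H^1(X,\End\sigma)$ is a morphism $\sigma\to\sigma[1]$. It acts on $\sigma^\vee$ by minus its transpose, and on tensor products by the Leibniz rule. This gives an operator $d_\kappa$ of degree one on $H_\tau(\sigma)$. We call $\kappa$ \emph{undetected} if $d_\kappa=0$ for all tests.

\begin{prop}\label{prop:crit}
Let $\sigma$ be an irreducible local system on $X$. If $H^1(X,\End\sigma)$ contains no nonzero undetected class, then $\sigma$ is of geometric origin.
\end{prop}

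\begin{proof}
Replacing $N$ by its direct image with compact supports, we may assume in each test that $Y=X^m$. The de Rham cohomology of $N\otimes(\cE^{e_1}\boxtimes\dots\boxtimes\cE^{e_m})$ along $X^m$, suitably shifted, is then a perfect complex $\cC_\tau$ on $\LS$ whose fibre at $\sigma'$ has cohomology $H_\tau(\sigma')$. The sets
\[
Z_\tau=\{\sigma'\mid\dim H_\tau(\sigma')\geq\dim H_\tau(\sigma)\}
\]
are closed, and their intersection $Z$ is the intersection of finitely many of them.

\medskip

\emph{Step 1: $\sigma$ is an isolated point of $Z$.} Otherwise there is a holomorphic family $\sigma_s$ in $Z$, parametrized by a disc, with $\sigma_0=\sigma$ and $\sigma_s\not\simeq\sigma$ for $s\neq0$. Its monodromy representation $\varrho_s$ cannot be conjugate to $\varrho_0$ to all orders in $s$, for its character would then be constant. So after conjugation $\varrho_s\equiv(1+s^jc)\varrho_0$ modulo $s^{j+1}$, where $c$ is a cocycle with nonzero class $\kappa$.

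Fix a test. By means of a triangulation, $H_\tau(\sigma_s)$ is computed by a finite-dimensional graded space with a differential $d(s)=d_0+s^jd_1+\cdots$, where $d_1$ induces $\pm d_\kappa$. If $d_\kappa\neq0$, there is $v\in\ker d_0$ with $d_1v\notin\operatorname{im}d_0$. Then $d(s)$ has larger rank than $d_0$ for small $s\neq0$, which contradicts $\sigma_s\in Z_\tau$. So $\kappa$ is undetected, contrary to the hypothesis.

\medskip

\emph{Step 2: $Z$ is the support of a direct summand of some $\cC_\tau$.} For a given test, let $k$ and $l$ be the dimensions of the even and odd parts of $H_\tau(\sigma)$, and $k',l'$ those for $\sigma'$. The Euler characteristic does not depend on the local system of rank $n$, so $k'-l'=k-l$. If $kl=0$, then $Z_\tau$ is all of $\LS$ and we discard the test.

Otherwise let $S_\lambda$ be the Schur functor of the rectangle with $k$ rows and $l$ columns. It kills a super vector space of dimension $(k'|l')$ if and only if $k'<k$ and $l'<l$, see \cite[Cor.~1.9]{Del}. Schur functors commute with derived fibres, so the support of $S_\lambda(\cC_\tau)$ is exactly $Z_\tau$. A finite tensor product of such complexes has support $Z$. By the K\"unneth formula it is a direct summand of $\cC_{\tau_0}$ for a product test $\tau_0$.

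The irreducible local system $\sigma$ is a closed point of $\LS$. By Step 1 our complex therefore has a nonzero direct summand $\cC$ supported at $\sigma$ alone.

\medskip

\emph{Step 3: conclusion}, along the lines of \cite{Fae}. Choose a point $\xi\colon\operatorname{Spec}\CC\to\Bun$ with $\xi^!\mathrm{Aut}_\sigma\neq0$, and put $F=\xi_!\CC$. As $\cC$ is perfect, Thm.~\ref{thm:GL} ii) gives
\[
R\Hom(\cC\star F,\mathrm{Aut}_\sigma)=R\Hom(F,\cC^\vee\star\mathrm{Aut}_\sigma)=\cC_\sigma^\vee\otimes\xi^!\mathrm{Aut}_\sigma\neq0 .
\]
So $\cC\star F\neq0$. For $x\in X$, the structure sheaf is a direct summand of $\cE^-_x\otimes\cE^+_x$. Hence $\mathcal K=\mathrm H_+(\cC\star F)$ is nonzero as well.

By Thm.~\ref{thm:GL} i), the object $\cC_{\tau_0}\star F$ is obtained from $F$ by a Hecke functor, tensor product with a complex of geometric origin on $X^m$, and direct image along $X^m$. So on each chart of finite type of $\Bun\times X$, the object $\mathrm H_+(\cC_{\tau_0}\star F)$ is a bounded regular holonomic complex of geometric origin. The same holds for its direct summand $\mathcal K$. For a suitable point $\xi'$, the $!$-restriction of $\mathcal K$ to $\{\xi'\}\times X$ is thus a nonzero complex of geometric origin on $X$.

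On the other hand, $\cC$ is bounded and coherent, since $\LS$ is quasi-smooth. It is therefore a finite extension of shifts of sheaves $i_*\chi$, where $i\colon B\Gm\to\LS$ is the residual gerbe at $\sigma$ and $\chi$ is a character. By the projection formula $\cE^+\otimes i_*\chi\simeq i_*\chi'\boxtimes\sigma$ for another character $\chi'$. So $\mathcal K=(\cE^+\otimes\cC)\star F$ is a finite extension of objects $F'\boxtimes\sigma$ with $F'\in\cD(\Bun)$. Every simple constituent of its restriction to $\{\xi'\}\times X$ is then isomorphic to $\sigma$, and $\sigma$ is of geometric origin.
\end{proof}

\subsection{Return to the Elliptic Curve}

\begin{thm}\label{thm:rigid}
Let $K\in\PE$ be $\ast$-rigid. Assume that the monodromy on $\varphi(K)$ and the generic determinant of $\Ad K$ have finite order. Then $K$ is of geometric origin.
\end{thm}

Given the first hypothesis, the second always holds after a twist. Indeed $\Ad K$ is a summand of a convolution power of $K$, so by \eqref{eq:TS} its generic determinant has local monodromies of finite order. This determinant is thus the product of a character of finite order and a character $\chi$ of $\pi_1(E)$. One twists by a root of $\chi^{-1}$ of order $\rk\Ad K$.

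\begin{proof}
Write $G=G_K\subseteq\GL(V)$ and $\fg=\Lie G$.

\medskip

\emph{Step 1: removing the ramification.} Let $\ell$ be a large prime, not dividing the order of the monodromy on $\varphi(K)$. Let $c\in E$ be a point of infinite order such that $\Ad K$ is smooth at $2c$. Apply Thm.~\ref{thm:inst} to $\SL_2$, with $A=T$ and $B=\frac1\ell\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$. The standard representation gives a sheaf $K_0$ with group $\SL_2$, of rank one, with local monodromies $e^{\pm2\pi i/\ell}$ at $\pm c$. After a twist $K_0$ has finite monodromy, so it is of geometric origin.

The sheaf $\Ad K_0$ is singular at $2c$, so $\Ad K_0\not\simeq\Ad K$. By Goursat's lemma the group of $K\oplus K_0$ is $G\times\SL_2$. Hence
\[
K'=K\ast K_0=j_*L'[1]
\]
is simple. By \eqref{eq:TS} the monodromy on $\varphi(K')$ has finite order and no eigenvalue one. So the local monodromies of $L'$ have finite order, dividing some integer $m$.

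Choose a cyclic cover $q\colon X\to E$ of degree $m$, with group $\Gamma$, which is totally ramified over the singular points of $K'$ and over at least one further point. Then $q^*L'$ extends to a local system $\sigma$ on $X$. A loop around the further point generates $\Gamma$ and acts trivially on $L'$. So $\sigma$ has the same monodromy group as $L'$ and is irreducible. The sheaf $K'$ is the $\Gamma$-invariant summand of $\Sigma=q_*\sigma[1]$, and $K$ is a summand of $K'\ast K_0^\vee$. It therefore suffices to show that $\sigma$ is of geometric origin. By Prop.~\ref{prop:crit}, we must show that an undetected class $\kappa\in H^1(X,\End\sigma)$ is zero.

We use the following observation. If $M$ is a direct summand of $\tilde M$, with inclusion $\iota$ and projection $\varpi$, a class $\tilde\mu\colon\tilde M\to\tilde M[1]$ has a \emph{compression} $\varpi\tilde\mu\iota$ to $M$. Compression commutes with the Leibniz rule, for $\otimes$ as well as for $\ast$. If the operator induced on some cohomology group is zero, so are its compressions.

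\medskip

\emph{Step 2: $\kappa$ comes from $K$.} For $\gamma\in\Gamma$, apply the test $H^*(X,\sigma^\vee\otimes\gamma^*\sigma)$ to the descent isomorphism. This shows that $\kappa$ is $\Gamma$-invariant. So $q_*\kappa$ restricts to a class $\kappa'\in\Ext^1(K',K')$, and $\kappa=q^*\kappa'$ away from the ramification points. Restriction to a dense open subset is injective on $H^1(X,\End\sigma)$, so it is enough to prove that $\kappa'=0$. The class $\kappa'$ is locally trivial, because the preimage under $q$ of a small disc is a union of discs.

The cohomology of the stalk at $0$ of $\Sigma^{\ast n_1}\ast K_0^{\ast n_2}$ is given by a test, with $Y$ the fibre over $0$ of the sum map $X^{n_1}\times E^{n_2}\to E$. It follows that $(\kappa'\oplus0)^{(n)}$ acts by zero on the stalk cohomology at $0$ of $(K'\oplus K_0)^{\ast n}$. By adjunction, its composition with any morphism to $\delta_0$ vanishes.

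We apply Lem.~\ref{lem:inv} to the representation $(V\otimes\CC^2)\oplus\CC^2$ of $G\times\SL_2$. It puts $\kappa'\oplus0$ in $\Def(\fg\oplus\fsl_2)$. The component in $\Def(\fsl_2)$ vanishes, as one sees on the summand $K_0$. Thus
\[
\kappa'=\kappa_K\ast\id_{K_0}\qquad\text{with}\quad\kappa_K\in\Def(\fg)\subseteq\Ext^1(K,K).
\]
The class $\kappa_K$ is the compression of $\kappa'\ast\id_{K_0^\vee}$ to the summand $K\ast\delta_0$, so it is locally trivial. By Prop.~\ref{prop:rigid}, $\kappa_K=\eta\cdot\id_K$ with $\eta\in H^1(E,\CC)$.

\medskip

\emph{Step 3: $\eta=0$.} Write $\Ad K=j_*\mathcal L[1]$, with $\mathcal L$ of rank $r$ on $U$. For some $n\geq1$ it is a summand of $K^{\ast n}$, hence of $\tilde M=(\Sigma\ast K_0^\vee)^{\ast n}$. By \eqref{eq:eta}, the class induced by $\kappa$ on $\tilde M$ compresses to $\eta\cdot\id$ on $\Ad K$. The local system $\det\mathcal L$ has finite monodromy, so
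\[
H^*_c\bigl(U,\ (\det\mathcal L)^{-1}\otimes\tilde M^{\otimes r}\bigr)
\]
is given by a test, with $Y$ the $r$-fold fibre product of $(X\times E)^n$ over $U$. The summand $\Lambda^r\mathcal L$ of $\mathcal L^{\otimes r}$ contributes $H^*_c(U,\CC)$, up to shift. On it $d_\kappa$ compresses to cup product with $\pm r\eta$, which must therefore vanish. Since $H^1_c(U,\CC)$ surjects onto $H^1(E,\CC)$, Poincar\'e duality gives $\eta=0$. Hence $\kappa'=0$.
\end{proof}

\section{Motivic Sheaves with Prescribed Tannaka Group}\label{sec:main}

\subsection{Connected Reductive Groups}

\begin{thm}\label{thm:main}
Let $E$ be a complex elliptic curve and $G$ a connected reductive group. There is a fully faithful tensor functor $\Phi\colon\Rep(G)\to\PE$ all of whose values are of geometric origin. In particular $G\simeq G_K$ for $K=\Phi(V)$ with $V$ faithful. One can arrange moreover that:
\begin{enumerate}[i)]
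\item if $G$ is almost simple, then $\rk\Phi(V)=I(V)$ for all $V$;
\item if $E$ is defined over $\overline\QQ$, then each simple $\Phi(V)$ is either a skyscraper at a point of $E(\overline\QQ)$, or $j_*L[1]$ with $L$ a direct summand of $R^if_*\CC$ for a smooth projective morphism $f\colon Y\to U\subseteq E$ defined over $\overline\QQ$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume first that $G$ is almost simple and simply connected. Take a rigid datum with $b$ rational (Thm.~\ref{thm:data}). Divide $B$ by a large integer, so that the $\Lambda^j\fg$ and the fundamental representations are small. Let $\Phi$ be the functor of Thm.~\ref{thm:inst}. The local monodromies of $\Phi(\fg)$ are quasi-unipotent, so we can twist $\Phi$ to make the generic determinant of $\Phi(\fg)$ of finite order.

Let $V$ be a fundamental representation. The sheaf $\Phi(V)$ is simple, its group is the image of $G$ in $\GL(V)$, and its adjoint sheaf is $\Phi(\fg)$. It is $\ast$-rigid by Cor.~\ref{cor:nu}, and the monodromy $\exp(2\pi ib)$ on its vanishing cycles has finite order. By Thm.~\ref{thm:rigid} it is of geometric origin. Every simple value of $\Phi$ is a summand of a convolution product of these sheaves, so it is of geometric origin too. Statement i) is Thm.~\ref{thm:inst} i).

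\medskip

A general $G$ is a quotient of $\tilde G=G_1\times\dots\times G_k\times\Gm^d$ by a finite central subgroup, with the $G_i$ almost simple and simply connected. It suffices to treat $\tilde G$. Construct $\Phi_i$ for each $G_i$ as above. The singular points of $\Phi_i(\fg_i)$ are $0$ and the images of the roots under $a_i$. As $\dim A_i>0$, we can choose the $a_i$ so that these sets are pairwise different. For $\Gm^d$ take the skyscrapers at $d$ points which are linearly independent over $\ZZ$.

Convolution gives a tensor functor $\Phi\colon\Rep(\tilde G)\to\PE$ with values of geometric origin. It corresponds to a subgroup $H\subseteq\tilde G$ which surjects onto each $G_i$ and onto $\Gm^d$. As $H$-modules the $\fg_i$ are simple, nontrivial and pairwise non-isomorphic, while $\Lie\Gm^d$ is trivial. The submodule $\Lie H$ surjects onto each of these, so it is all of $\Lie\tilde G$. Hence $H=\tilde G$ and $\Phi$ is fully faithful.

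\medskip

For ii), the group $E(\overline\QQ)$ contains all torsion points and has infinite rank. So we can choose the $a_i$ and the $d$ points in it. By \eqref{eq:TS}, every $\Phi(V)$ then has its singular points in $E(\overline\QQ)$. Let $\Phi(V)=j_*L[1]$ be simple, with $L$ a summand of $R^if_*\CC$ for a smooth projective $f\colon Y\to U$ over $\CC$. Spread $f$ out to a smooth projective morphism $\mathcal Y\to\mathcal U\subseteq E\times Z$ over a smooth $\overline\QQ$-variety $Z$, with fibre $f$ at $z_0\in Z(\CC)$. We may assume that the complement of $\mathcal U$ is finite \'etale over $Z$ and contains $\{p\}\times Z$ for each singular point $p$. Over a small ball around $z_0$, the inclusion of $U$ in $\mathcal U$ is a homotopy equivalence. So there $\pr_E^*L$ is a summand of the $i$-th direct image from $\mathcal Y$. We restrict to a point of $Z(\overline\QQ)$ in this ball.
\end{proof}

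\begin{rem}
Katz asked for a conceptual reason for the occurrence of $G_2$, see \cite[Rem.~5.2]{Kat15} and \cite[\S4.2]{CDRS}. The ranks $2$, $8$ and $18$ which \cite{CDRS} computes for the summands of the convolution square of a seven-point sheaf are the Dynkin indices of the representations of $G_2$ of dimensions $7$, $14$ and $27$. By Thm.~\ref{thm:inst}, they are the ranks produced by an instanton of charge one, and this mechanism exists for every simple group.
\end{rem}

\begin{rem}
The proof gives no equations for the families $f$, nor a bound on their dimension. It does not treat disconnected groups, and Thm.~\ref{thm:rigid} leaves open the case where the monodromy on $\varphi(K)$ is quasi-unipotent but not of finite order.
\end{rem}

\end{document}
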